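\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\def\P{{\mathbb P}}
\def\BC{{\mathbb C}}
\def\BR{{\mathbb R}}
\def\BD{{\mathbb D}}
\def\CO{{\mathcal O}}
\def\M{{\mathcal M}}
\def\Leb{{\mathfrak m}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{On the Complement of $n-1$ Hypersurfaces in $\P^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and Statement of Results}

Xu \cite{X} and Chen \cite{C1} bounded from below the number of points in
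which a curve can meet a very general plane curve. Their motive was the
plane case of the following problem, which goes back to Kobayashi and
Zaidenberg.

\begin{question}\label{q1}
Let $D=D_1+\dots+D_k\subset\P^n$ be a union of very general hypersurfaces
of total degree $d\ge 2n+1$. Is $\P^n\backslash D$ Kobayashi hyperbolic?
\end{question}

Here ``very general'' allows us to discard countably many proper
subvarieties of the parameter space. Algebraic curves give no obstruction
\cite{C2,PR}. The difficulty is to pass from them to {\it entire curves},
i.e., nonconstant holomorphic maps from $\BC$. The logarithmic form of
Lang's conjecture \cite{L} predicts that a variety has no entire curves if
all its closed subvarieties are of log general type. (Subvarieties are taken
irreducible and of positive dimension. A variety is of log general type if
$K+\Delta$ is big on a simple normal crossing compactification of a
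resolution, with boundary $\Delta$.)

Question \ref{q1} gets harder as $k$ decreases. Green \cite{G} treated
$2n+1$ hyperplanes, and the case $k\ge n+1$ follows from the degeneracy
theorem of Noguchi, Winkelmann and Yamanoi \cite{NWY}. For $k=1$ the answer
is positive in large degree \cite{BrD}. It is also positive for
$d\ge2n+1$ outside a set of equations of measure zero, by recent work of
Guo, Hou and Xie (see \cite{GHX1} and \cite[\S1]{GHX3}). The same authors
settled the case $n=2$ by means of the following result
\cite[Theorem 1.2]{GHX2}.

\begin{thm}[Guo--Hou--Xie]\label{tghx}
Let $\Delta$ be a simple normal crossing divisor, possibly empty, on a smooth
projective surface $S$. If $K_S+\Delta$ is big, then no entire curve in
$S\backslash\Delta$ is Zariski dense.
\end{thm}

The analogous statement is open in dimension three and higher. We answer
Question \ref{q1} in every dimension, with the conjectured degree bound,
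when $k\ge n-1$.

\begin{thm}\label{t1}
Let $D\subset\P^n$ be a union of $k\ge n-1$ very general hypersurfaces of
any given degrees with sum at least $2n+1$. Then $\P^n\backslash D$ is
complete hyperbolic and hyperbolically embedded in $\P^n$.
\end{thm}

The number $2n+1$ is sharp, since the complement of $2n$ general hyperplanes
contains a line minus two points. For $n=3$ the theorem covers every
reducible case. For example:

\begin{cor}
The complement of a very general surface of degree at least $6$ in $\BC^3$
is hyperbolic.
\end{cor}

Theorem \ref{t1} comes from a case of Lang's conjecture in which nothing is
assumed to be general.

\begin{defn}
The {\it strata\/} of a sum $D=D_1+\dots+D_k$ of effective Cartier divisors
on $X$ are the sets $\bigcap_{i\in I}D_i\backslash\bigcup_{j\notin I}D_j$.
Those with $I\ne\emptyset$ are the {\it boundary strata}.
\end{defn}

\begin{thm}\label{t2}
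Let $X$ be a projective variety and let $D=D_1+\dots+D_k$ be an ample sum of
effective Cartier divisors whose boundary strata contain no entire curves.
Suppose that $U=X\backslash D$ has a morphism to a semi-abelian variety with
fibers of dimension at most two. If every closed subvariety of $U$ is of log
general type, then $U$ is complete hyperbolic and hyperbolically embedded
in $X$.
\end{thm}

\begin{cor}\label{c2}
Let $D$ be a simple normal crossing divisor on a smooth projective variety
$X$. Suppose that either
\begin{enumerate}
\item $X=\P^n$ and $D$ has at least $n-1$ components, or
\item $\dim X=3$, $D$ is the support of an effective ample divisor and
$H^0(\Omega^1_X(\log D))\ne0$.
\end{enumerate}
If all closed subvarieties of all strata are of log general type, then
$X\backslash D$ is complete hyperbolic and hyperbolically embedded in $X$.
\end{cor}

The proof of Theorem \ref{t2} is a maximum principle. The entire curves along
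which a fixed unit is an exponential form a compact space. On it we choose a
translation invariant measure that pushes the curves as far out as possible.
Secants between nearby curves give a derivation of nonpositive height. We
prolong it to an algebraic vector field, and use that field to push the
curves further out.

Several ideas come from earlier work. Reduction to exponential type was used
by Berteloot and Duval \cite{BD}, and invariant measures on entire curves by
Tsukamoto \cite{T}. Secants in a measured family of leaves appear in
\cite{GHX2}, where they are controlled by a differential equation; our
Proposition \ref{psec} needs no equation. Lemma \ref{ljet} is a form of
Demailly's averaging over jets \cite{D}, combined with a product formula as
in \cite[\S2]{GHX3}. The variation of leafwise metrics is used as in
\cite{Y,Br}. Theorem \ref{tghx} serves only to exclude entire curves that lie
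on surfaces.

Section \ref{s2} deduces the other results from Theorem \ref{t2}, whose proof
occupies Sections \ref{s3}--\ref{s6}. We do not reach the case $k\le n-2$ of
Question \ref{q1}, and the last section ends with the reasons. All varieties
are complex.

\section{Proof of Theorem \ref{t1}}\label{s2}

Green's criterion \cite{G}, \cite[\S3.6]{K} says that $X\backslash D$ is
complete hyperbolic and hyperbolically embedded if no stratum contains an
entire curve.

\begin{proof}[Proof of Corollary \ref{c2}]
Strata of dimension at most two contain no entire curves, by Theorem
\ref{tghx} and uniformization. In case (2) we apply Theorem \ref{t2} to the
quasi-Albanese map, which is nonconstant.

In case (1) we use induction on the dimension of the stratum. Let $P_j$ be
the equation of $D_j$ and $d_j$ its degree. On a stratum of dimension at
least three, fix $l\notin I$. The units $P_j^{d_l}/P_l^{d_j}$, $j\notin I$,
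define a map to a torus. The closure of a fiber meets $D_l$ only inside
$D_1\cap\dots\cap D_k$, which has dimension at most one. So the fibers have
dimension at most two and Theorem \ref{t2} applies.
\end{proof}

Theorem \ref{t1} now follows from the next lemma. We include the argument,
which is that of \cite{V,PR}, because we need it for all strata.

\begin{lem}
If $D\subset\P^n$ is a union of very general hypersurfaces of total degree
$d\ge2n+1$, then every closed subvariety of every stratum is of log general
type.
\end{lem}

\begin{proof}
Let $B\subset\prod H^0(\CO(d_i))$ be the simple normal crossing locus and
$\mathcal D\subset\P^n\times B$ the universal divisor. The bundle
$T_{\P^n\times B}(-\log\mathcal D)\otimes\CO(1)$ is globally generated.
Indeed, the action of $GL_{n+1}$ gives logarithmic vector fields that surject
onto $T_{\P^n}$. At a point over $x\in\P^n$, the kernel is spanned by the
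Euler fields of the factors of $B$ and by the polynomials vanishing at $x$.
The latter are spanned by the $(x_aX_b-x_bX_a)X^\beta$, which are linear in
$x$.

Let $T$ be the logarithmic tangent bundle of
$\bigcap_{i\in I}\mathcal D_i$ along the remaining components. It is a
quotient of the restriction of $T_{\P^n\times B}(-\log\mathcal D)$, so $T(1)$
is globally generated. On a fiber, $\det T^*=\CO(d-n-1)$.

A subvariety of codimension $c\le n-1$ in a very general stratum moves, with
a log resolution $(\overline Y,\Delta)$, in a family over a base \'etale over
$B$. Restricting logarithmic forms to the total space of this family gives a
generically surjective map
$\bigwedge^cT\otimes\CO(d-n-1)\to\CO(K_{\overline Y}+\Delta)$ on
$\overline Y$. So $K_{\overline Y}+\Delta-(d-n-1-c)H$ is effective, where $H$
is the hyperplane class, and $d-n-1-c\ge1$.
\end{proof}

\section{A Compact Family of Entire Curves}\label{s3}

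We assume the hypotheses of Theorem \ref{t2} from now on. By Green's
criterion it is enough to show that $U$ contains no entire curve. Suppose
that it does, and let $Y\subset U$ be a minimal closed subvariety containing
one. Then every entire curve in $Y$ is Zariski dense in $Y$.

Embed $X$ in $\P^N$ so that $U=X\cap\BC^N$. Let $x=(x_1,\dots,x_N)$ be the
coordinates and $\phi=\frac12\log(1+|x|^2)$. We measure derivatives in the
Fubini--Study metric, so that $\Delta(\phi\circ f)=|f'|^2$.

If $f_j:\BD\to Y$ are discs with $|f_j'(0)|\to\infty$, Brody's lemma gives a
subsequence of maps $f_j(z_j+\eps_jz)$, with $\eps_j\to0$, converging to an
entire curve with bounded derivative. By Hurwitz's theorem the limit lies in
one stratum, hence in $Y$. So $Y$ contains an entire curve with bounded
derivative, and there is an $M$ such that
\begin{equation}\label{ebd}
|f'(0)|\le M\quad\text{for every disc } f:\BD\to Y\cap\{\phi>M\}.
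\end{equation}

\begin{lem}\label{llip}
If $f:\BC\to Y$ has $|f'|\le A$, then $u=\phi\circ f$ is Lipschitz, with a
constant depending only on $A$.
\end{lem}

\begin{proof}
On a disc of center $z_0$ and radius $d$, write $u=h-p$ with $h$ harmonic and
$p$ the Green potential of $\Delta u$. Then $h\ge0$, so
$|\nabla h(z_0)|\le2h(z_0)/d$. Taking $d=1$ gives $|\nabla u|\le C(1+u)$.
Hence $u$ and $\nabla u$ are bounded within distance one of $\{u\le M\}$.
This set is nonempty by \eqref{ebd}, unless $f$ is constant.

Now let $d>1$ be the distance from $z_0$ to this set. By \eqref{ebd},
$\Delta u\le C(1+d-|z-z_0|)^{-2}$ on the disc. Integrating, we get
$p\le C\log(1+d-|z-z_0|)$ and $|\nabla p(z_0)|\le C$. So $h\le C$ at some
point with $|z-z_0|=d-1$. Harnack's inequality gives $h(z_0)\le Cd$, whence
$|\nabla u(z_0)|\le C$.
\end{proof}

Such a curve has Nevanlinna characteristic $O(r)$, while an entire curve in
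an abelian variety has characteristic at least $cr^2$. So $Y$ maps into a
coset of the torus part of the given semi-abelian variety. This map is
nonconstant, since $\dim Y\ge3$ by Theorem \ref{tghx} and uniformization.
Among its coordinates choose a maximal set of units $w_1,\dots,w_q$ on $Y$
that are multiplicatively independent modulo constants. Then $q\ge1$, and
$\BC(Y)$ has transcendence degree at most two over $\BC(w_1,\dots,w_q)$.

We have $|\log|w_j||\le C(1+\phi)$. So along an entire curve with bounded
derivative, each $w_j$ is a nonconstant exponential $ce^{az}$. It follows that
\[
\M=\{f:\BC\to Y\text{ holomorphic}:\ w_1\circ f=ce^{iz}
\text{ for some } |c|=1\}
\]
is nonempty. It is invariant under real translations of $z$.

We will use the following form of Hopf's lemma twice. It reduces to the usual
one in the variable $\sqrt z$.
\begin{equation}\label{eslit}
\begin{split}
&\text{If $h>0$ is superharmonic on $\{|z|<\eps\}\backslash(-\eps,0]$,}\\
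&\text{then $h\ge c\re\sqrt z$ near $0$ for some $c>0$.}
\end{split}
\end{equation}

\begin{prop}\label{pcpt}
$\M$ is compact for locally uniform convergence in $\BC^N$.
\end{prop}

\begin{proof}
The derivatives $|f'|$ are uniformly bounded on $\M$, since otherwise Brody's
lemma would give an entire curve in $Y$ with $w_1$ constant. By Lemma
\ref{llip} it remains to bound $f(0)$.

Suppose that $L_j=\phi(f_j(0))\to\infty$. A subsequence of
$L_j^{-1}\phi(f_j(L_jz))$ converges to a Lipschitz function $\psi$ with
$\psi(0)=1$ and $\psi\ge c|\im z|$. By \eqref{ebd}, $\psi$ is harmonic where
it is positive. So $\psi$ has a zero by Liouville's theorem, and all its
zeros are real. At a zero nearest to the origin, \eqref{eslit} contradicts
the Lipschitz bound.
\end{proof}

Among the translation invariant probability measures on $\M$, choose one that
\begin{equation}\label{emax}
\text{maximizes}\quad\int|f(0)|^2\,d\mu(f).
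\end{equation}
We may take this measure $\mu$ to be ergodic.

The $w_j^{\pm1}\circ f$ are bounded on $\BR$, so
$w_j\circ f=c_je^{i\omega_jz}$ with $\omega_j$ real. The $\omega_j$ and
$|c_j|$ are almost surely constant. The $\omega_j$ are linearly independent
over $\mathbb Q$, because $f$ is Zariski dense. Hence $(c_1,\dots,c_q)$ is
uniformly distributed on a product of circles. Finally, no $f\in\M$ has a
real period. Otherwise it would be a Laurent polynomial in an exponential,
and $Y$ would be a curve.

\section{Heights and Secants}\label{s4}

\begin{defn}
A {\it system\/} is a random sequence $\xi$ of meromorphic functions on
$\BC$, each of characteristic $O(r)$, whose law is invariant and ergodic under
real translations. We require that $\xi$ include the coordinates of a random
$f\in\M$ with law $\mu$. An {\it extension\/} of $\xi$ is a system obtained
by adjoining more functions.
\end{defn}

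An increasing union of systems is a system. Two extensions have a common
extension, namely an ergodic component of their relatively independent
joining.

Fix a countable algebraically closed field $\Bbbk\subset\BC$ over which $Y$
and the $w_j$ are defined. By ergodicity, a polynomial in the members of
$\xi$ vanishes identically with probability $0$ or $1$. So they generate a
countable field $K\supset\Bbbk(Y)$.

A random object is {\it stationary\/} if it depends measurably and
equivariantly on $\xi$. The {\it intensity\/} of a stationary measure $\nu$
on $\BC$ is $I(\nu)=\mathbb E\,\nu\{0\le\re z<1\}$. Let $\Leb$ be Lebesgue
measure on the real axis. For $\nu\ge0$ the ergodic theorem gives, almost
surely,
\begin{equation}\label{eerg}
\frac{\nu\{|z|<L\}}{2L}\to I(\nu),\qquad\text{and}\qquad
\frac{\nu(L\,\cdot)}{L}\to I(\nu)\Leb\ \text{ if } I(\nu)<\infty.
\end{equation}

Call a function $N\ge0$ {\it negligible\/} if, on each of the half-planes
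$\pm\im z>0$, it is the sum of a convergent Poisson integral and a Green
potential. By dominated convergence, $N(Lz)/L\to0$ in $L^1_{\rm loc}(\BC)$.

Let $g\in K^*$. By \eqref{eerg}, its zeros, its poles and its spherical area
measure $\alpha$ have finite intensity. The integral of $\im z/|z+i|^2$
against $\alpha$ over the upper half-plane has expectation at most
$\pi I(\alpha)$. So $g$ has bounded characteristic there, and likewise in the
lower half-plane. Nevanlinna's representation reads
\begin{equation}\label{enev}
\log|g|=\tau_\pm(g)\,|\im z|+N_g-N_{1/g}\qquad(\pm\im z>0).
\end{equation}
Here $N_g$ is the Poisson integral of $\log^+|g|$ plus the Green potential of
the poles of $g$. The numbers $\tau_\pm(g)$ are constant by ergodicity.

We obtain non-archimedean absolute values on $K$, trivial on $\Bbbk$. The two
{\it ends\/} are $|g|_\pm=e^{\tau_\pm(g)}$, and the {\it finite places\/} are
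$|g|_{(\xi,z)}=e^{-2\pi\ord_zg}$. For a function $\Phi$ of these places put
\[
\int\Phi=\Phi(+)+\Phi(-)+\mathbb E\sum_{0\le\re z<1}\Phi(\xi,z).
\]
Let $m=(m_i)$ be a nonzero vector over $K$, and write
$\Delta\log|m|=\alpha_m+2\pi\operatorname{div}m$. Here $\alpha_m$ is the area
measure of the projective curve $[m]$ and
$\operatorname{div}m=\min_i\operatorname{div}m_i$. Taking the Laplacian of
$\lim L^{-1}\log|m(Lz)|$ and using \eqref{eerg} and \eqref{enev}, we get
\begin{equation}\label{eprod}
\int\log\max_i|m_i|_v=I(\alpha_m).
\end{equation}
This is positive if $[m]$ is nonconstant. For a single function it is the
product formula $\int\log|g|_v=0$.

\begin{lem}\label{lint}
Let $u$ be a stationary, locally integrable function. Let $\nu$ be a
stationary signed measure with $I(|\nu|)<\infty$ and $\Delta u+\nu\ge0$. If
$u\le\lambda_\pm|\im z|+N$ with $N$ negligible, then
$I(\Delta u+\nu)\le\lambda_++\lambda_-+I(\nu)$.
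\end{lem}

\begin{proof}
By Jensen's formula and \eqref{eerg}, the mean of $u/L$ on $|z|=L$ tends to
$I(\Delta u)/\pi\in(-\infty,\infty]$. Averaging the upper bound over large
annuli shows that this limit is at most $(\lambda_++\lambda_-)/\pi$.
\end{proof}

In what follows, $F$ denotes a field with $\Bbbk(Y)\subset F\subset K$ that is
finitely generated over $\Bbbk$, and $G\subset F^*$ denotes a finite set of
generators. For a $\Bbbk$-derivation $\delta:F\to K$ put
\[
\|\delta\|_{G,v}=\max_{g\in G}\frac{|\delta g|_v}{|g|_v}\quad(v=\pm),\qquad
\|\delta\|_{G,v}=\max_{g\in G}\frac{|\delta g|_v}{\max(1,|g|_v)^2}
\quad(v\text{ finite}).
\]
At each place this is the maximum norm in certain {\it coordinates}, each of
the form $\delta g$, $\delta g/g$ or $\delta g/g^2$. For a $K$-space $W$ of
derivations with basis $\delta_1,\dots,\delta_r$, define the {\it height}
\[
h_G(W)=\int\log\|\delta_1\wedge\dots\wedge\delta_r\|_{G,v},
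\]
the norm being the largest minor. The height is independent of the basis,
increases with $G$, and is unchanged in an extension. It is additive in exact
sequences if quotients carry the quotient norms.

For a nonzero derivation defined on any subfield of $K$, let $\|\delta\|_v$
be the supremum of the above ratios over all nonzero $g$ in that subfield.
By monotone convergence,
\[
h(\delta):=\int\log\|\delta\|_v=\sup_Gh_G(K\delta).
\]

\begin{prop}\label{psec}
For all $F$, $G$ and $\eps>0$, there is an extension with a nonzero
derivation $\delta:F\to K$ such that $\delta w_1=0$ and $h_G(K\delta)<\eps$.
\end{prop}

\begin{proof}
We may assume that $G$ contains $w_1$ and the nonzero $x_i$, and that the
elements of $G$ are members of $\xi$. By Egorov's theorem there is a set
$\Xi$ of positive probability on which the following hold uniformly as
$L\to\infty$. For $g\in G$, the functions $L^{-1}\log|g(Lz)|$ converge in
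$L^1_{\rm loc}$, and the zeros and poles of $g$ satisfy \eqref{eerg}. For each
interval $J$ with rational endpoints, the translates of $\xi$ by points of
$LJ$ equidistribute.

By Poincar\'e recurrence we can find $\xi\in\Xi$ and translates
$\xi_j\in\Xi$ of $\xi$, by nonzero multiples of $2\pi$, with $\xi_j\to\xi$.
Let $g$ and $g_j$ denote the corresponding realizations of $g\in G$, and put
\[
m_j=(g_j/g-1)_{g\in G},\qquad u_j=\log|m_j|.
\]
The vector $m_j$ is nonzero because $f$ has no period, and its
$w_1$-component vanishes. Let $\nu_j$ be $2\pi$ times the sum over $G$ of the
zeros of $g$ and the poles of $g_j$. Then $\Delta u_j+\nu_j\ge0$. Moreover
$\nu_j(L\,\cdot)/L\to b\Leb$ uniformly in $j$, for a constant $b\ge0$.

\smallskip\noindent{\it Step 1: the large scale.}
Consider the mean of $u_j/L$ on $|z|=L$. For fixed $L$ it tends to $-\infty$
with $j$. For fixed $j$ its lower limit as $L\to\infty$ is at least $-b/\pi$,
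by Jensen's formula. So it equals $-b-1$ at some $L_j\to\infty$.

The positive parts of $p_j(z)=u_j(L_jz)/L_j$ tend to zero in $L^1_{\rm loc}$,
since $g_j$ and $g$ have the same rescaled limit. Adding local potentials of
the rescaled $\nu_j$ makes the $p_j$ subharmonic. Hence a subsequence
converges to a function $p\le0$ such that $p+\frac b2|\im z|$ is subharmonic.
The convergence is in $L^1_{\rm loc}$ of the plane, and also of the unit
circle and of $\BR$. The sub-mean value inequality gives $p(0)<0$. So
$\Omega=\{t\in\BR:p(t)<0\}$ is open and nonempty.

We claim that some compact interval $J\subset\Omega$ with rational endpoints
satisfies
\begin{equation}\label{eflux}
(\Delta p)(J)<\eps|J|.
\end{equation}
If not, then $\Delta p\ge\eps\Leb$ on $\Omega$, and $p$ is subharmonic and
negative on the connected set $(\BC\backslash\BR)\cup\Omega$. If
$\Omega=\BR$, then $p$ is constant, which is absurd. Otherwise let $t_0$ be an
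endpoint of a component of $\Omega$, so that $p(t_0)=0$. By \eqref{eslit}, the
mean of $p$ on $|z-t_0|=r$ is at most $-c\sqrt r$ for small $r$. By the
sub-mean value inequality for $p+\frac b2|\im z|$, it is at least $-br/\pi$.
This contradiction proves the claim.

\smallskip\noindent{\it Step 2: the unit scale.}
Translate the quadruple
\[
\bigl(\xi,\ \xi_j,\ \Delta u_j+\nu_j,\ [m_j]\bigr)
\]
by a uniformly distributed point of $L_jJ$. The first two entries each
converge in law to the given system. By \eqref{eflux}, the expected mass of
the third on $[0,1]\times[-R,R]$ has upper limit at most
$b+(\Delta p)(J)/|J|<b+\eps$, for every $R$. So the third entry is tight.

Now let $\sigma_j$ be nonzero holomorphic vectors on a disc such that
$\Delta\log|\sigma_j|$ has bounded mass. After multiplying by zero-free
functions to remove the harmonic part of $\log|\sigma_j|$, a subsequence
converges to a nonzero holomorphic vector. Applied to $m_j$ with its
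denominators cleared, this shows that the fourth entry is tight for local
convergence in measure.

Pass to a limit in law $(\xi,\xi',\eta,[m])$. By Skorokhod's theorem we may
assume that the convergence is almost sure. The limit law is translation
invariant and $I(\eta)<b+\eps$. As $p<0$ on $J$, the realizations of $G$ in
$\xi$ and $\xi'$ agree at $0$. By invariance they agree everywhere. So the
translated $\nu_j$ tend to the measure $\nu$ of zeros and poles of $G$, of
intensity $b$. Replace the limit by an ergodic component that still has
$I(\eta)<b+\eps$ and the given system as its first marginal.

Locally write the two translated realizations of $g$ as reduced fractions
$a_j/c_j$ and $a_j'/c_j'$, with $a_j,a_j'\to a$ and $c_j,c_j'\to c$. The
$g$-component of $m_j$ is $(a_j'c_j-a_jc_j')/(a_jc_j')$. By the compactness
statement above, $[m]$ has a local representative
\[
m=(\sigma_g/ac)_{g\in G},\quad\text{with $\sigma_g$ holomorphic and}\quad
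\Delta\log|m|=\eta-\nu.
\]
In particular $\alpha_m\le\eta$. So the ratios of the $m_g$ have
characteristic $O(r)$, and they define an extension.

Let $P$ be a polynomial relation among the elements of $G$. Taylor's formula
gives $\sum_g g\,(\partial P/\partial g)\,m_{j,g}=O(|m_j|^2)$ at a general
point, where $m_j\to0$. Hence $\sum_g g\,(\partial P/\partial g)\,m_g=0$. So
there is a derivation $\delta$ with $[\delta g/g]=[m]$, and $\delta w_1=0$.

If $\delta$ is rescaled locally so that $\delta g/g=m_g$, then
$\delta g=\sigma_g/c^2$, and its norm at a finite place is at most one. Thus,
for any scaling,
\[
\log\|\delta\|_{G,(\xi,z)}\le\log\max_g|\delta g/g|_{(\xi,z)}+2\pi\ord_zm .
\]
By \eqref{eprod},
$h_G(K\delta)\le I(\alpha_m+2\pi\operatorname{div}m)=I(\eta-\nu)<\eps$.
\end{proof}

\section{An Algebraic Vector Field}\label{s5}

The derivation just obtained has values in a larger field. The aim of this
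section is to find one that preserves a finitely generated field.

\begin{prop}\label{pvf}
In some extension there are a field $F$ and a derivation $\delta:F\to F$ such
that $\delta w_1=0$, $\delta$ is nonzero on $\Bbbk(Y)$, and $h(\delta)\le0$.
\end{prop}

Put $E_i=\Bbbk(w_1,\dots,w_i)$ and let $E$ be one of these fields. We write
$\rk(F/E)\ge r$ if, for all $G$ and $\eps>0$, some extension has a subspace
$W\subset\Der_E(F,K)$ with $\dim W\ge r$ and $h_G(W)<\eps$. This does not
change when the system is extended. Proposition \ref{psec} says that
$\rk(F/E_1)\ge1$ for every $F$.

\begin{lem}\label{lgt}
$\rk(\Bbbk(Y)/E_q)\le1$.
\end{lem}

\begin{proof}
We may assume that the relative transcendence degree is two. Let
$\delta_1,\delta_2$ be a basis of the $E_q$-derivations of $\Bbbk(Y)$. We must
show that their span has positive height for some $G$.

Let $(\overline Y,\Delta)$ be a simple normal crossing compactification of a
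resolution $\widetilde Y$ of $Y$, over $\Bbbk$. Each place has a center on
$\overline Y$. For a finite place it lies in $\widetilde Y$, since $f$ lifts
to $\widetilde Y$. We claim that the forms $d\log w_j$ are independent in the
fiber of $\Omega^1(\log\Delta)$ at almost every center.

At an end, each $w_j$ is a unit times a monomial in local equations of
$\Delta$. The numbers $\tau_\pm(w_j)=\mp\omega_j$ are independent over
$\mathbb Q$. So the matrix of exponents, which is the matrix of residues of
the $d\log w_j$, has rank $q$.

For the finite places, consider the map
$\widetilde Y\times\BC\to(\BC^*)^q$ given by
$(y,z)\mapsto(w_j(y)e^{-i\omega_jz})_j$. Its critical values lie in countably
many locally closed complex submanifolds of positive codimension, and these
meet a product of circles in a null set. So $(c_j)$ is almost surely a
regular value. The image of $(d\log w_j)_j$ at $f(z)$ already contains
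$(\omega_j)_j$, so it is all of $\BC^q$. This proves the claim.

Cover $\overline Y$ by finitely many open sets on which $\Omega^1(\log\Delta)$
has a frame $d\log y_i$, the $y_i$ being units off $\Delta$. Let $G$ contain
all the $y_i$. Choose independent sections $s_0,s_1$ of some
$e(K_{\overline Y}+\Delta)$. Let $\theta$ be the wedge product of lifts of the
fields $w_j\partial/\partial w_j$, and put
$a_l=s_l((\delta_1\wedge\delta_2\wedge\theta)^{\otimes e})$. This does not
depend on the lifts, and by the claim they can be taken logarithmic at any
given center. Hence $|a_l|_v\le\|\delta_1\wedge\delta_2\|_{G,v}^e$. As
$a_1/a_0$ is nonconstant along $f$, the height is positive by \eqref{eprod}.
\end{proof}

\begin{lem}\label{lprol}
Suppose that $\rk(F/E)=1$. Then in some extension there is a nonzero
$\delta\in\Der_E(F,K)$ with $h(\delta)\le0$. Normalize it so that
$\delta a_0=1$ for some $a_0\in F$, and let $F^+=F(\delta F)$. Then
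$\rk(F^+/E)\le1$, and every nonzero $E$-derivation of $F^+$ of height
$\le0$ restricts to a nonzero multiple of $\delta$.
\end{lem}

\begin{proof}
Choose $G$ and $\eps_0>0$ such that $h_G(W)\ge2\eps_0$ whenever
$\dim W\ge2$, in any extension. The height of a plane is at most the sum of
the heights of two lines spanning it. So there is exactly one line $K\delta$
with $h_G<\eps_0$, lines being compared in a common extension. Applying
$\rk\ge1$ with larger $G$ and smaller $\eps$ gives $h(\delta)\le0$. Put
$\gamma=h_G(K\delta)\le0$. Every subspace of $\Der_E(F,K)$ has $h_G\ge\gamma$.

Let $G^+$ be a set of generators of $F^+$ containing $G$ and all nonzero
ratios of the elements $\delta g/g^i$, for $g\in G$ and $i=0,1,2$. Let
$W\subset\Der_E(F^+,K)$, and let $W_0$ and $W_1$ be the kernel and image of
restriction to $F$. Then $h_{G^+}(W)\ge h_{G^+}(W_0)+h_G(W_1)$.

For $\delta'\in W_0$, the composite $\delta'\delta$ is a derivation of $F$
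that kills $a_0$. So the map
\[
W_0\to\Der_E(F,K)/K\delta,\qquad\delta'\mapsto\delta'\delta,
\]
is injective. Its norm at $v$ is at most $\|\delta\|_{G,v}$. Indeed, let $a$
be a largest coordinate of $\delta$ at $v$. Then
$\delta'\delta\equiv a\,\delta'(\delta/a)$ modulo $\delta$, and the nonzero
coordinates of $\delta/a$ are elements of $G^+$ of absolute value at most one.

If $r=\dim W_0>0$, the preimage of the image of this map has dimension $r+1$.
Hence $2\eps_0\le h_{G^+}(W_0)+(r+1)\gamma$, and so
$h_{G^+}(W)\ge2\eps_0-r\gamma\ge2\eps_0$. Therefore a nonzero $W$ with
$h_{G^+}(W)<\eps_0$ has $W_0=0$ and $W_1=K\delta$.
\end{proof}

\begin{lem}\label{ljet}
Let $F\subset F_\infty\subset K$ and let $\delta:F_\infty\to F_\infty$ be a
derivation with $h(\delta)\le0$. Let $a_0,\dots,a_r\in F$ be such that
$\delta a_0=1$ and the $\delta^ja_i$, $i,j\ge1$, are algebraically independent
over $F$. Suppose that $\delta|_F=\sum_{i=0}^r(\delta a_i)\partial_i$ for
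derivations $\partial_i:F\to F$. Then the span $V$ of the $\partial_i$ has
dimension $r+1$, and $h_G(V)\le0$ for every $G$.
\end{lem}

\begin{proof}
The $\partial_i$ are dual to the $da_i$, which gives the dimension. A
{\it chart\/} is a tuple $y=(y_0,\dots,y_r)$ of nonzero elements of the form
$g$, $1+g$ or $1+1/g$, with $g\in G$, such that
$J_y=\det(\partial_iy_j/y_j)\ne0$. For each place $v$ there is a chart $y(v)$,
consisting of units if $v$ is finite, with
\[
|J_{y(v)}|_v=\|\partial_0\wedge\dots\wedge\partial_r\|_{G,v}.
\]

Let $\partial^y_i$ be the basis of $V$ dual to the $d\log y_i$. Form the
polynomial ring $\mathcal A=F[u^y_{ij}:0\le i\le r,\ j\ge1]$, with the
derivation $d$ given by $du^y_{ij}=u^y_{i,j+1}$ and
$da=\sum_i(\partial^y_ia)u^y_{i1}$ for $a\in F$. This is the ring of functions
on jets of curves tangent to $V$. Every other chart $y'$ gives free generators
$u^{y'}_{ij}=d^j\log y'_i$ of the same ring. We give $u_{ij}$ weight $j$. The
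$i$th {\it row degree\/} of a monomial is its total degree in
$u_{i1},u_{i2},\dots$. Let $\|Q\|_{y,v}$ be the largest absolute value of a
coefficient of $Q\in\mathcal A$ in the chart $y$.

Choose a finite set $\Sigma\subset F$ containing all $\partial^y_i\log y'_l$
and all $J_y/J_{y'}$, such that $\Bbbk[\Sigma]$ is stable under all
$\partial^y_i$. Let $R_t\subset F$ be the space of polynomials of degree at
most $t$ in $\Sigma$, and put $H_v=\max(1,\max_{a\in\Sigma}|a|_v)$. In the
expansion of $u^{y'}_{ij}$ in the chart $y$, the coefficient of a monomial of
degree $p$ is an integer combination of terms
$\partial^y_{i_1}\cdots\partial^y_{i_p}\log y'_i$. So it lies in $R_{Cp}$,
with $C$ independent of $j$.

Consider the monomials of weight at most $m$ in the $u_{ij}$ with $j\le e$.
Put $n_e=(r+1)e+1$ and $\ell=(m/n_e)\sum_{j\le e}1/j$. As $m\to\infty$, the
exponents multiplied by $j/m$ equidistribute in a simplex. A uniform point of
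that simplex has coordinates $\zeta_{ij}/S$, where $S$ is a sum of $n_e$
independent exponential variables including the $\zeta_{ij}$. As $\sum1/j$
diverges and $\sum1/j^2$ converges, each row degree divided by $\ell$ tends to
$1$ in every $L^p$, $p<\infty$, when $m\to\infty$ and then $e\to\infty$. Fix
$\eps>0$, and call a monomial {\it balanced\/} if all its row degrees are
within $\eps\ell$ of $\ell$.

Fix a chart $y^0$. We seek a nonzero $Q$ that is a combination of balanced
monomials in $y^0$ with coefficients in $R_{\eps\ell}$, and that involves only
balanced monomials in every other chart. An unbalanced monomial of degree $p$
imposes at most
\[
\dim R_{Cp+\eps\ell}\le C_\eps(1+p/\ell)^{\#\Sigma}\dim R_{\eps\ell}
\]
linear conditions over $\Bbbk$. By the $L^p$ convergence there are fewer
conditions than unknowns for $m\gg e\gg1$. So $Q$ exists.

Suppose that two charts $y,y'$ differ only in the entry of index $0$. Then
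$u^y_{0j}$ is $(J_y/J_{y'})u^{y'}_{0j}$ plus other terms. Give the variables
of row $0$ grade one and all the others grade two. Each other term has a grade
$s\ge2$, and so has degree at most $2(s-1)$. The grades of two balanced
monomials differ by $O(\eps\ell)$. So when one contributes to the other, the
other terms used have total degree $O(\eps\ell)$, and $J_y/J_{y'}$ occurs with
exponent $\ell+O(\eps\ell)$. Any two charts are joined by at most $r+1$ such
exchanges, up to order. Therefore
\begin{equation}\label{eq}
\|Q\|_{y,v}\le|J_{y^0}/J_y|_v^{\ell}\,H_v^{C\eps\ell}
\qquad\text{for all $y$ and $v$,}
\end{equation}
with $C$ independent of $\eps$.

Reparametrizations $t\mapsto t+b_2t^2+\cdots$ over $\Bbbk$ act in each chart
by substitutions with constant coefficients, so they preserve \eqref{eq}. They
act through a unipotent group, so the span of the orbit of $Q$ contains a
nonzero invariant. Taking a homogeneous component, we may assume that $Q$ is
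invariant and of some weight $m'\ge0$.

For $c\in F_\infty^*$, let $Q(c\delta)$ be the result of substituting
$c\delta$ for $d$. Invariance gives $Q(c\delta)=c^{m'}Q(\delta)$. It also
shows that $Q$ is determined by its restriction to the jets with $da_0=1$ and
$d^ja_0=0$ for $j>1$. So $Q(\delta)\ne0$, by the independence of the
$\delta^ja_i$.

At an end we have $|\delta^j\log y_i|_v\le\|\delta\|_v^j$. At almost every
finite place there is an $a\in F_\infty$ with $|a|_v=\|\delta\|_v$, and
$\delta/a$ preserves the valuation ring. In both cases
$|Q(\delta)|_v\le\|Q\|_{y(v),v}\|\delta\|_v^{m'}$. The product formula and
\eqref{eq} give
\[
0\le-\ell\,h_G(V)+C\eps\ell\int\log H_v+m'h(\delta).
\]
Divide by $\ell$, use $h(\delta)\le0$, and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pvf}]
If $\rk(F/E_i)=0$, then $i>1$ and $\rk(F/E_{i-1})\le1$. Indeed, the functional
$\delta\mapsto\delta w_i/w_i$ has norm at most one when $w_i\in G$. So its
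kernel in any subspace $W$ has height at most $h_G(W)$.

Start with $F=\Bbbk(Y)$ and $i=q$, where the rank is at most one by Lemma
\ref{lgt}. If $\rk(F/E_i)=1$, replace $F$ by $F^+$. If $\rk(F/E_i)=0$, replace
$i$ by $i-1$. The rank stays at most one, and $i$ can drop only finitely
often. After the last drop, Lemma \ref{lprol} gives a tower
$F_0\subset F_1\subset\cdots$ with $\rk(F_j/E_i)=1$, and an $E_i$-derivation
$\delta$ of its union, such that
\[
\delta a_0=1,\qquad F_{j+1}=F_j(\delta F_j),\qquad h(\delta)\le0 .
\]
If $i=q$, then $F_0=\Bbbk(Y)$. If $i<q$, then $\rk(F_0/E_{i+1})=0$, so
$\delta w_{i+1}\ne0$. In either case $\delta$ is nonzero on $\Bbbk(Y)$.

Choose $j$ so that $F=F_{j+1}$ has the least possible transcendence degree $r$
over $F_j$, and let $a_1,\dots,a_r$ be a transcendence basis. Differentiating
minimal equations gives $\delta F\subset F+\sum_lF\delta a_l$. So $F_{j+1+p}$
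is generated over $F$ by the first $p$ derivatives of the $a_l$. These are
algebraically independent, by the minimality of $r$. Lemma \ref{ljet} now
gives $r+1\le\rk(F/E_i)=1$. So $r=0$ and $\delta F\subset F$.
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s6}

We will move $f$ along the integral curves of $\delta$. The difficulty is to
parametrize them on discs of one radius, holomorphically in $z$. We use the
following theorem.

\begin{thm}[Berndtsson, Yamaguchi]\label{tby}
Let $S$ be a Stein Riemann domain over $\BC^2$ with coordinates $(z,s)$. Let
$H_z$ be the space of square integrable holomorphic forms $h\,ds$ on the fiber
$S_z$.
\begin{enumerate}
\item Let $e_z\in H_z^*$ be a linear combination, with holomorphic
coefficients, of values of $h$ and its derivatives along local holomorphic
sections. Then $\log\|e_z\|$ is subharmonic or identically $-\infty$.
\item Suppose that $s$ is bounded on $S$. Let $-\varphi(P)$ be the Robin
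constant at $P$, in the coordinate $s$, of the component of the fiber through
$P$. Then $\varphi$ is plurisubharmonic.
\end{enumerate}
\end{thm}

For (1) see \cite{B} and, on Stein manifolds, \cite{GZ}. For (2) see
\cite{Y,MY}. The fibers need not be connected. In fact (2) follows from (1),
since $\varphi=\lim j^{-2}\log\det\Gamma_j$, where $\Gamma_j$ is the Gram
matrix of the first $j$ Taylor coefficients.

\begin{lem}\label{lrob}
Let a Riemann surface with a Green function contain a coordinate disc $|t|<r$,
and let $-\varphi$ be the Robin constant in this coordinate. Then
$\varphi(0)\le\log(1/r)$, and $|\partial_t\varphi|\le C/r$ on $|t|<r/2$, with
$C$ absolute.
\end{lem}

\begin{proof}
The first bound is the monotonicity of Green functions. For the second, we may
take $r=1$ and $t=0$, and by exhaustion we may take the surface compact with
smooth boundary. Let $\varrho$ be a first derivative of a fixed radial bump
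function supported in $|t|\le\frac12$, and let $P$ be its Green potential. By
the symmetry of the Green function and the mean value property, it is enough
to bound $P(0)$.

As $\int\varrho=0$, Poincar\'e's inequality on the disc gives
$\|\nabla P\|^2=2\pi\int\varrho P\le C\|\nabla P\|$. So $P$ has oscillation at
most $C$ on $|t|\le\frac12$. It also has a zero there. Otherwise it would have
one sign everywhere, although its flux through the boundary is zero.
\end{proof}

Let $F$ and $\delta$ be as in Proposition \ref{pvf}. By the product formula we
may rescale $\delta$ so that $\delta x_1=1$, say. Write
\[
\lambda_\pm=\log\|\delta\|_\pm,\qquad
\|\delta\|_{(\xi,z)}=e^{2\pi n(z)},\qquad\nu=2\pi\sum_zn(z)[z].
\]
Then $I(|\nu|)<\infty$, and $h(\delta)\le0$ says that
\begin{equation}\label{eh}
\lambda_++\lambda_-+I(\nu)\le0.
\end{equation}

Choose generators $g=(g_1,\dots,g_m)$ of $F$, closed under inversion and
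including the nonzero $x_i$, such that $\Bbbk[g]$ is stable under $\delta$.
Let $Z\subset\BC$ be the discrete set where some $g_i$ has a pole or
$n(z)\ne0$. By Cauchy's method of majorants,
\begin{equation}\label{emaj}
|\delta^jg_i/(j!\,g_i)|\le(C|g|^C)^j .
\end{equation}
So $g(z,s)=\sum_j(\delta^jg)(z)s^j/j!$ is holomorphic near
$(\BC\backslash Z)\times\{0\}$. Here $x(z,s)\in Y$, the function $w_1$ does
not depend on $s$, and $x_1(z,s)=x_1(z,0)+s$.

Let $S$ be the domain of existence of $g(z,s)$ over $\BC^2$. It is Stein, by
the theorems of Hartogs and Oka. The quantities attached to $S$ below are
stationary. They are measurable because $S$ is exhausted by finite unions of
bidiscs, each reached by a finite chain of continuations.

For $z\notin Z$, a {\it plaque of radius $r$\/} is a coordinate $t=s+O(s^2)$
at $(z,0)$ with the following properties. Its inverse embeds the disc $|t|<r$,
minus a discrete set, in $S_z$. The map $x$ is holomorphic on the whole disc.
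On smaller discs, everything depends holomorphically on $z$. The punctures
affect neither Green functions nor square integrable forms. We use two kinds
of plaques.

\smallskip\noindent{\it First kind.} Take $t=s$, and take $r$ at most the
radius of convergence $R(z)$ of $g(z,\cdot)$. The dependence on $z$ is
holomorphic because $g$ solves a polynomial differential equation. We have
$\tau_\pm(\delta^jg_i/g_i)\le j\lambda_\pm$. So \eqref{enev} and \eqref{emaj}
give one negligible function $N$ with
\[
\log(1/R(z))\le\lambda_\pm|\im z|+N(z).
\]

\smallskip\noindent{\it Second kind.} Let $z_0\in Z$. Choose $g_0\in F$,
holomorphic at $z_0$, such that $a=\delta g_0$ has order $-n(z_0)$. Then
$\delta_0=\delta/a$ preserves the ring of elements of $F$ holomorphic at
$z_0$. For $h$ in this ring, the functions $\delta_0^jh/j!$ are holomorphic on
a fixed small disc about $z_0$, and they obey a bound $C^j$ on its boundary.
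By the maximum principle, $\sum_j(\delta_0^jh)t_0^j/j!$ converges near
$(z_0,0)$. Apply this to $g_i$ or $1/g_i$, for each $i$. The parameter $t_0$
is the increment of $g_0$, so distinct values of it give distinct points of
$S$. With $t=t_0/a(z)$ we get, for $z\ne z_0$ near $z_0$, plaques of radius
$c|z-z_0|^{n(z_0)}$. For small $c$ we have $|s|<1$ on them, and $x$ is
uniformly bounded.

\smallskip
Lemma \ref{lint} and \eqref{eh} now give the following principle.

\begin{itemize}
\item[$(*)$] Let $u\not\equiv-\infty$ be stationary and subharmonic on
$\BC\backslash Z$, and let $\kappa>0$. If $u\le\kappa\log(1/r)+C$ for all
these plaques, then $\Delta u=-\kappa\nu$.
\end{itemize}
Indeed, $\Delta u+\kappa\nu$ is a positive stationary measure of intensity
zero.

\begin{prop}\label{pcoord}
There is a stationary coordinate $\sigma=s+O(s^2)$, holomorphic near
$(\BC\backslash Z)\times\{0\}$, with the following properties.
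\begin{enumerate}
\item Near each $z_0\in Z$, the map $x(z,\sigma)$ is holomorphic and bounded
for $z\ne z_0$ and $|\sigma|<c|z-z_0|^{n(z_0)}$.
\item The Hartogs radius $\rho(z)$ of $x(z,\sigma)$ is either identically
infinite or satisfies $\Delta\log\rho=\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
By Hartogs' theorem, $-\log\rho$ is subharmonic on $\BC\backslash Z$ or
identically $-\infty$, for any choice of $\sigma$. Let $\beta(z)$ be the norm
of evaluation at $(z,0)$ on $H_z$. Then $\beta\le C/r$ for every plaque. By
ergodicity, one of the following two cases holds almost surely.

\smallskip\noindent{\it Case 1: $\beta\not\equiv0$.}
By Theorem \ref{tby} and $(*)$, $\Delta\log\beta=-\nu$. So locally off $Z$,
evaluation at $(z,0)$ has a holomorphic multiple $e_0$ of norm one. Let $e_1$
be evaluation at $(z,s)$, for a fixed small $s$. For every holomorphic
function $c(z)$,
\[
\frac{\|e_0+\eps ce_1\|^2-1}{2\eps}
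=\re\bigl(c\langle e_1,e_0\rangle\bigr)+O(\eps)
\]
is subharmonic when $\eps>0$. Letting $\eps\to0$, with
$c=\pm1,\pm i,\pm z,\pm iz$, shows that $\langle e_1,e_0\rangle$ is
holomorphic in $z$. So the form $\theta_z\in H_z$ of least norm that equals
$ds$ at $(z,0)$ depends holomorphically on $z$. Its norm is $1/\beta$.

Put $\sigma=\int_0^s\theta_z$. On the half $|t|<r/2$ of a plaque we have
$|\partial_t\sigma|\le C/(r\beta)$. So $\sigma$ has an inverse on the disc
$|\sigma|<cr^2\beta$. This gives (1), because
$\beta\asymp|z-z_0|^{-n(z_0)}$. It also gives
$\log\beta-\log\rho\le2\log(1/r)+C$, and (2) follows from $(*)$ with
$\kappa=2$.

\smallskip\noindent{\it Case 2: $\beta\equiv0$.}
Then the component of $S_z$ through $(z,0)$ has no nonzero square integrable
holomorphic form. This is classical. The Bergman kernel is positive on a
surface with a Green function (see, e.g., \cite{GZ}). On a parabolic surface,
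its vanishing at a point means that the harmonic function with a dipole $1/s$
there is meromorphic. That function embeds the surface in $\P^1$ with polar
complement.

For $T\ge1$, let $\varphi_T$ be the function of Theorem \ref{tby} for
$S\cap\{|s|<T\}$. By Lemma \ref{lrob}, Lemma \ref{lint} applies to
$\varphi_T(z,0)$, with $\max(\lambda_\pm,0)$ in place of $\lambda_\pm$. So
$\Delta\varphi_T(z,0)+\nu$ is positive, and its intensity is bounded
independently of $T$.

Fix a family of plaques over a small disc disjoint from $Z$, and write
$\varphi_T$ in their coordinate $t$. For large $T$, Lemma \ref{lrob} gives
$|\partial_t\varphi_T|\le C/r$ on the half plaques, and hence
$|\varphi_T(z,t)-\varphi_T(z,0)|\le C$. So the local mass of
$\partial_z\partial_{\bar z}\varphi_T$ is bounded in probability. On the other
hand, $\partial_t\partial_{\bar t}\varphi_T$ is a constant multiple of the
Bergman kernel of the fiber \cite{S}, which decreases to zero. By the
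Cauchy--Schwarz inequality for the positive current $dd^c\varphi_T$, the local
mass of $\bar\partial(\partial_t\varphi_T)$ tends to zero in probability.

Let $A$ be a weak limit of the bounded functions $2\partial_t\varphi_T$ of
$(\xi,z,t)$, along one subsequence for both kinds of plaques. Then $A$ is
stationary and holomorphic, and $|A|\le C/r$ on the half plaques. Like
$2\partial_t\varphi_T$, it transforms under a change of coordinate as
$\sigma''/\sigma'$ does. Define $\sigma=t+O(t^2)$ by
$\partial_t^2\sigma=A\,\partial_t\sigma$. It has an inverse on $|\sigma|<cr$.
This gives (1) and $\rho\ge cr$, and (2) follows from $(*)$.
\end{proof}

We can now conclude. If $\rho$ is finite, write $\rho=|b|$, where $b$ is a
meromorphic function with $\ord_zb=n(z)$. It is unique up to a constant of
modulus one. If $\rho$ is infinite, let $b$ be any meromorphic function with
these orders. Put
\[
f_\zeta(z)=x(z,\sigma)\big|_{\sigma=b(z)\zeta},
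\]
for $|\zeta|<1$ in the first case and $\zeta\in\BC$ in the second. By
Proposition \ref{pcoord}(1), the Taylor coefficients in $\zeta$ extend
holomorphically across $Z$. By the maximum principle the series converges
there too. The equations of $Y$ persist and $w_1\circ f_\zeta=w_1\circ f$. So
the $f_\zeta$ form a holomorphic family in $\M$, with $f_0=f$ and
$\partial_\zeta(x_1\circ f_\zeta)|_{\zeta=0}=b$.

If $\rho$ is infinite, this contradicts Proposition \ref{pcpt} and Liouville's
theorem. If $\rho$ is finite, choose $\zeta$ uniformly on the circle
$|\zeta|=\frac12$. The law $\mu'$ of $f_\zeta$ does not depend on the choice
of $b$, so it is translation invariant. By Parseval's identity,
\[
\int|f(0)|^2\,d\mu'\ \ge\ \int|f(0)|^2\,d\mu+\tfrac14\,\mathbb E\,\rho(0)^2
\ >\ \int|f(0)|^2\,d\mu .
\]
This contradicts \eqref{emax}, and Theorem \ref{t2} is proved. \qed

\medskip
Two obstacles stand between this argument and the remaining cases of Question
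\ref{q1}. The first is that Proposition \ref{pcpt} needs a nonconstant unit to
fix the parametrization of the curves, and the complement of an irreducible
hypersurface has none. The second is the dimension of the fibers. Proposition
\ref{psec} holds without any bound on it, but Lemma \ref{lgt} does not. For
larger fibers one would have to move $f$ inside leaves of dimension two or
more, and we know no substitute for Lemma \ref{lrob} on such leaves.

\end{document}
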